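# On completeness of the nested Markov model

Claude

*Autonomous unpublished manuscript*

## Summary

Directed acyclic graphs with hidden variables restrict the law of the observed data through equalities and inequalities. The nested Markov model collects the known equalities. It is known to miss none when the observed variables take finitely many values, but the question has been open beyond that case. We prove completeness on arbitrary state spaces, for densities bounded away from zero and infinity. We also find the tangent space of every nested Markov model, and show that the hidden variable model has the same tangent space whenever its mechanisms are bounded away from zero and infinity. Our approach resembles the arm-dependent recoding used to test the binary instrumental variable model. As an application, we settle a conjecture of Becsi and Hoban on models with negative probabilities: it holds for every graph and every positive law, and an instrumental inequality shows that it can fail for laws with zeros.

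## 1. Introduction

Graphs with hidden variables are a standard way to describe unmeasured confounding. Consider a directed acyclic graph whose observed vertices $V=\{1,\ldots,n\}$ are numbered in topological order. Without loss of generality, hidden vertices have no parents (Evans, 2016). Write ${\rm pa}(S)$ for the set of observed parents of members of $S\subseteq V$, and call the members of $S\setminus{\rm pa}(S)$ the *sinks* of $S$. Two observed vertices are *siblings* if they share a hidden parent. The connected components of $S$ under this relation are its *districts*, and $\mathcal D(S)$ is the set of districts.

Each observed variable $X_v$ takes values in an arbitrary measurable space with a reference probability measure $\nu_v$. We assume only that $0<\nu_v(B_v)<1$ for some set $B_v$. Densities, identities and bounds refer to $\nu=\prod_v\nu_v$, and $\mathcal P$ is the set of densities bounded away from zero and infinity.

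A *system* consists of mutually independent hidden variables, collected in $U$, and mechanisms $k_v(x_v\mid x_{{\rm pa}(v)},U)$. Each $k_v$ depends on $U$ only through the hidden parents of $v$ and satisfies $\int k_v\,d\nu_v=1$. The *kernels* of the system are
$$q_S(x)=E\Big\{\prod_{v\in S}k_v(x_v\mid x_{{\rm pa}(v)},U)\Big\}\qquad(S\subseteq V).$$
The hidden variable model $\mathcal M$ consists of all $q_V\in\mathcal P$ arising from nonnegative mechanisms. A system, and its density $q_V$, are *regular* if the mechanisms are bounded away from zero and infinity. A system is *signed* if its mechanisms are bounded but not necessarily nonnegative.

In all these cases $q_\emptyset=1$, the kernel $q_S$ depends only on $x_{S\cup{\rm pa}(S)}$, and
$$q_S=\prod_{J\in\mathcal D(S)}q_J,\qquad \int q_S\,d\nu_v=q_{S\setminus\{v\}}\quad(v\text{ a sink of }S).\tag{1}$$
Let $\mathcal R$ contain the sets obtained from $V$ by repeatedly passing to a district or deleting a sink. Its members with exactly one district are the *intrinsic* sets, which form a collection $\mathcal I$. We call a family $(q_S)_{S\in\mathcal R}$ of integrable real functions *consistent* if it has the properties just listed.

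The nested Markov model $\mathcal N$ consists of all $q_V\in\mathcal P$ belonging to a nonnegative consistent family (Tian & Pearl, 2002; Evans & Richardson, 2019; Richardson et al., 2023). The family is determined by $q_V$, and $\mathcal M\subseteq\mathcal N$.

Two graphs show the kinds of constraint that arise:
$$\text{(a)}\ \ Z\to D\to Y,\ \ D\leftarrow U\to Y;\qquad\text{(b)}\ \ Z\to D\to W\to Y,\ \ D\leftarrow U\to Y.$$
In (b), the nested model requires $\int p(y\mid z,d,w)p(d\mid z)\,d\nu_D$ to be free of $z$ (Robins, 1986; Verma & Pearl, 1990). In (a) it requires nothing, yet with binary variables $\mathcal M$ obeys instrumental inequalities (Pearl, 1995) such as
$${\rm pr}(D=0,Y=1\mid Z=1)+{\rm pr}(D=0,Y=0\mid Z=0)\le1.\tag{2}$$
The completeness problem asks whether $\mathcal M$ satisfies any *equality* that $\mathcal N$ does not. Such an equality would provide a new specification test and could improve efficiency.

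Although this problem is solved for finite state spaces, much less is known otherwise. Evans (2018) shows in the finite case that the two models have the same tangent cone at the uniform law and the same algebraic closure. His argument is finite-dimensional, and Evans (2023, §5) names this restriction as an obstacle to a theory for continuous variables. Shpitser et al. (2018) treat the Gaussian submodel. Bhattacharya et al. (2022) determine when $\mathcal N$ is saturated, and obtain its tangent space for a class of graphs whose constraints reduce to conditional independences. In related work, Becsi & Hoban (2026) conjecture that allowing negative probabilities turns the hidden variable model into exactly the nested model. They prove this for tree-structured correlation scenarios and for the triangle.

This paper establishes completeness for every graph and arbitrary state spaces. Our argument has parallels with two ideas of Wang et al. (2017): recode a variable differently in each arm, and ask which inequalities can be binding. They use these ideas to test (2). We work in the opposite direction, to construct hidden variables that generate a given law.

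## 2. Inequality constraints of the hidden variable model

We begin with graph (a) and binary variables. Wang et al. (2017) construct a variable equal to $\mathbf 1(D=0,Y=1)$ in arm $Z=1$ and to $1-\mathbf 1(D=0,Y=0)$ in arm $Z=0$. Inequality (2) says that the effect $\Delta$ of $Z$ on this variable is not positive. Under the model,
$$\Delta=-E\{{\rm pr}(D=1\mid Z=1,U)\,{\rm pr}(Y=1\mid D=0,U)+{\rm pr}(D=1\mid Z=0,U)\,{\rm pr}(Y=0\mid D=0,U)\},$$
so (2) is never binding at a regular law.

For a general graph the inequalities are unknown, so we need an argument that does not list them. Code $D$ and $Y$ as $\pm1$, with uniform reference measures. Suppose we wish to add $t^2b(z)c(d)y$ to the density of $(D,Y)$ given $Z$. This term looks like a direct effect of $Z$ on $Y$. Append a fair sign $\sigma$ to $U$ and construct
$$Q_D=\sigma\,b(Z)\,D,\qquad Q_Y=\sigma\,c(D)\,D\,Y.$$
Each variable is thus recoded according to the arm of its parent. Adding $tQ_D$ and $tQ_Y$ to the two mechanisms preserves their normalization, and for small $t$ it preserves regularity. On averaging over $\sigma$, the only change that survives is $t^2Q_DQ_Y=t^2b(z)c(d)y$.

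To extend this, let $H_C$ be the space of bounded functions $h$ of $x_{C\cup{\rm pa}(C)}$ such that $\int h\,d\nu_v=0$ for every sink $v$ of $C$. Define
$$\Lambda(h)=\inf\Big\{\sum_j\lambda_j^{1/n}:\ h=\sum_j\lambda_j\prod_{v\in V}b_{jv}(x_v),\ \lambda_j\ge0,\ |b_{jv}|\le1\Big\},$$
where the sums are countable. Then $\Lambda$ is subadditive and submultiplicative, $\Lambda(th)=|t|^{1/n}\Lambda(h)$, and $\|h\|_\infty\le\Lambda(h)^n$.

**Lemma 1.** *Let $C\in\mathcal I$ and $h\in H_C$, with $\Lambda(h)<\infty$. Any signed system with kernels $q_S$ can be changed into a signed system on the same graph with kernels*
$$\tilde q_S=q_S+\mathbf 1(C\subseteq S)\,h\,q_{S\setminus C}\qquad(S\subseteq V).\tag{3}$$
*No mechanism changes by more than $\kappa\max\{\Lambda(h),\Lambda(h)^n\}$, where $\kappa$ depends only on $n$ and the numbers $\nu_v(B_v)$.*

Parity constructions along a tree appear in Shpitser & Pearl (2006), and Evans (2018) uses related product perturbations at the uniform law. What we need from (3) is that it is exact at every starting system and leaves smaller kernels unchanged. The intrinsic kernels can therefore be corrected one at a time. This gives our first result; all proofs are in the Appendix.

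**Theorem 1.** *Let $p$ come from a regular system with $\Lambda(q_S)<\infty$ for all $S\subseteq V$. There is $\epsilon>0$ such that every $p'\in\mathcal N$ whose kernels satisfy $\max_{C\in\mathcal I}\Lambda(q'_C-q_C)<\epsilon$ is regular, and so belongs to $\mathcal M$. In particular:*

1. *if all state spaces are finite, then $\mathcal M$ and $\mathcal N$ coincide near every regular density;*
2. *if each $\nu_v$ is uniform on a finite set or a compact interval, and the mechanisms of a regular system are bounded in $C^r$ as functions of $x$, uniformly in $U$, with $r=n^2+1$, then $\mathcal M$ and $\mathcal N$ coincide on a $C^r$ neighbourhood of its density.*

*Remark 1.* In the finite case, equality of dimensions gives local agreement at generic points. Part 1 gives it at every regular point, so that no inequality restricts the model there.

*Remark 2.* The $C^r$ neighbourhood cannot be replaced by a uniform one, as a standard Bell-type argument shows. Take $Z_1\to Y_1\leftarrow U\to Y_2\leftarrow Z_2$, with uniform reference measures on $[0,1]$ for $Z_i$ and on $\{-1,1\}$ for $Y_i$. Regard an $N\times N$ Hadamard matrix $A$ as a step function on $[0,1]^2$. For $0<\epsilon<1$, the density $1+\epsilon y_1y_2A(z_1,z_2)$ lies in $\mathcal N$ and has $E\{Y_1Y_2A(Z_1,Z_2)\}=\epsilon$. Under $\mathcal M$ with uniform $Z_1,Z_2$, this expectation is at most
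$$N^{-2}\max_{\alpha,\beta\in[-1,1]^N}\alpha^{\rm T}A\beta\le N^{-1/2}.$$
Thus the density is outside $\mathcal M$ once $N>\epsilon^{-2}$. The neighbourhoods in the finite case can therefore shrink to a point as the state spaces are refined.

## 3. Equality constraints of the hidden variable model

We now remove the smoothness condition, using coordinates for $\mathcal N$. Let $H=\prod_{C\in\mathcal I}H_C$, with the uniform norm. For $g\in H$, put $g_J=0$ when $J\notin\mathcal I$, and define
$$\Phi_S(g)=\sum_{A\subseteq S}\ \prod_{J\in\mathcal D(A)}g_J\qquad(S\subseteq V),\tag{4}$$
where the term for $A=\emptyset$ is 1. This is an analogue, for general state spaces, of the discrete Möbius parameterizations of Drton & Richardson (2008) and Evans & Richardson (2019).

**Proposition 1.** *The map $g\mapsto\{\Phi_S(g)\}_{S\in\mathcal R}$ is a bijection from $H$ to the bounded consistent families. The set $\Omega=\{g\in H:\Phi_V(g)\in\mathcal P\}$ is open and connected, and $\Phi_V$ maps it bijectively onto $\mathcal N$.*

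With finite state spaces, an equality constraint is a polynomial in $p$. In general a larger class is needed, since the constraint in graph (b) integrates a ratio. Call $F:\mathcal P\to\mathbb R$ *admissible* if:

(i) $t\mapsto F(p_t)$ is real analytic whenever $p_t$ is a polynomial in $t$, with bounded functions as coefficients, that lies in $\mathcal P$ on an open interval;

(ii) $F(p_m)\to F(p)$ whenever $p_m\to p$ in measure and the $p_m$ are uniformly bounded away from zero and infinity.

This covers functionals built from $p$ and fixed bounded functions by finitely many sums, products and integrations, together with reciprocals, powers and logarithms of terms that stay bounded away from zero. An identity $R(p)=0$ between functions is represented by $F(p)=\int R(p)^2d\nu$.

**Theorem 2.** *A density $p\in\mathcal P$ belongs to $\mathcal N$ if and only if $F(p)=0$ for every admissible $F$ that vanishes on $\mathcal M$.*

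For estimation, the relevant form of completeness concerns tangent spaces. A path through $p$ is a family $p_t$ in the model, uniformly bounded away from zero and infinity, such that $(p_t-p)/t\to ps$ in $L^2(\nu)$ as $t\to0$. Under these bounds, this is differentiability in quadratic mean with score $s$. The tangent space is the closed linear span of the scores.

Let $\bar H_C$ be defined like $H_C$, with square-integrable functions in place of bounded ones. Let $C^+$ consist of $C$ and all siblings of its members.

**Theorem 3.** *Let $p=\Phi_V(g)\in\mathcal N$.*

1. *The tangent space of $\mathcal N$ at $p$ consists exactly of the functions*
$$s=\frac1p\sum_{C\in\mathcal I}h_C\,\Phi_{V\setminus C^+}(g),\qquad h_C\in\bar H_C,\tag{5}$$
*and this representation is unique.*
2. *If $p$ is regular, then $\mathcal M$ has the same tangent space at $p$.*

*In particular, at a regular density a pathwise differentiable parameter has the same efficiency bound in the two models.*

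For example, in graph (b) the intrinsic sets are the four singletons and $\{D,Y\}$. Formula (5) becomes
$$s=\frac{h_Z(z)}{q_Z}+\frac{h_W(d,w)}{q_W}+\frac{h_D(z,d)+h_Y(w,y)+h_{DY}(z,d,w,y)}{q_{DY}},$$
where $q_{DY}=p(d\mid z)p(y\mid z,d,w)$ and each $h$ integrates to zero over each variable in its subscript.

*Remark 3.* Write (5) as $s=Lh/p$, and let $L^*$ be the adjoint of $L$ with respect to $\nu$. Given any influence function $\varphi$, the efficient one is $Lh/p$, where $L^*(p^{-1}Lh)=L^*\varphi$. The proof shows that $L$ is bounded and bounded below. This equation therefore has a unique solution, depending continuously on $\varphi$.

## 4. Hidden variable models with negative probabilities

We apply the construction to the conjecture of Becsi & Hoban (2026). Its prototype is the fact that signed hidden variables reproduce all nonsignalling laws in a Bell experiment (Abramsky & Brandenburger, 2011; Al-Safi & Short, 2013). In this section the state spaces are finite, each $\nu_v$ is uniform, and laws may have zeros. A law is called nested Markov if its density is $q_V$ for a nonnegative consistent family.

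**Theorem 4.** *A probability density is generated by a signed system if and only if it equals $q_V$ for a consistent family of real functions. The hidden state spaces can be taken finite. Moreover:*

1. *for every graph, every nested Markov law is generated by a signed system;*
2. *the converse holds for strictly positive laws, and for all laws if no edge joins two observed vertices;*
3. *the converse fails in graph (b) for a law with zeros.*

The law in part 3 has $W=D$, which reduces graph (b) to graph (a). Nonnegativity of the nested kernels then forces (2), by the argument that Henson et al. (2014) use for generalized probabilistic theories. A signed system can violate (2).

## 5. Discussion

Inference in hidden variable graphs is often carried out in the nested Markov model, because the inequalities of the smaller model are hard to find. Our results justify this practice for continuous and mixed data. No admissible equality is lost, and at regular laws the efficiency bound is unchanged.

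The results in §§2 and 3 concern densities bounded away from zero and infinity relative to some product measure. This excludes, for example, dependent Gaussian laws, and we do not claim the conclusions there. We have also not constructed estimators attaining the bound in Theorem 3, which would require further conditions on the nuisance functions.

The inequalities remain useful for falsification. Remark 2 shows that, with continuous variables, a law can satisfy every equality and be uniformly as close to independence as we please, yet have no hidden variable representation.

## Appendix

### Identification of the kernels

The following argument is that of Tian & Pearl (2002). We include it because the functions are allowed to be signed.

**Lemma A1.** *In a consistent family with $q_V\in\mathcal P$, every $q_S$ is positive and bounded away from zero and infinity. It is obtained from $q_V$ by a fixed finite sequence of integrations, products and quotients.*

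*Proof.* Suppose the claim holds for $S\in\mathcal R$. By (1), it holds after deleting a sink. Now let $v_1<\cdots<v_m$ be the elements of $S$, and put $S_i=\{v_1,\ldots,v_i\}$. The last element of any set is a sink, so $S_i$ and $J\cap S_i$ belong to $\mathcal R$ for every $J\in\mathcal D(S)$. Each $q_{S_i}$ is an integral of $q_S$, and
$$q_{S_i}=\prod_{J\in\mathcal D(S)}q_{J\cap S_i},$$
since both sides equal the product over the districts of $S_i$. All these factors are therefore nonzero. Only the factor with $v_i\in J$ changes between $i-1$ and $i$. Telescoping gives
$$q_J=\prod_{i:\,v_i\in J}q_{S_i}/q_{S_{i-1}},$$
which proves the claim for each district $J$. ∎

### Proof of Lemma 1

We may assume $h\ne0$. Choose a representation with $\sum_j\lambda_j^{1/n}\le2\Lambda(h)$. Integrate out the variables outside $C\cup{\rm pa}(C)$, absorbing the resulting constants into a remaining factor. Then centre the factor belonging to each sink of $C$. Neither operation changes $h$, so
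$$h=\sum_j\lambda_j\prod_{v\in C\setminus{\rm pa}(C)}e_{jv}(x_v)\prod_{w\in{\rm pa}(C)}b_{jw}(x_w),$$
with $\int e_{jv}\,d\nu_v=0$, $|e_{jv}|\le2$ and $|b_{jw}|\le1$.

Put $s_w=\mathbf 1(x_w\in B_w)-\nu_w(B_w)$ for $w\in C$, and $s_w=1$ otherwise. Each $|s_w|$ is bounded away from zero. For $v\in C\cap{\rm pa}(C)$, put $e_{jv}=s_v$. For each $w\in{\rm pa}(C)$ choose a child $c(w)\in C$, and define
$$a_{jv}=e_{jv}(x_v)\prod_{w:\,c(w)=v}\frac{b_{jw}(x_w)}{s_w(x_w)}\qquad(v\in C).$$
Then $a_{jv}$ depends only on $x_v$ and $x_{{\rm pa}(v)}$, and $\int a_{jv}\,d\nu_v=0$. The factors $s_w$ cancel in the product, so $\sum_j\lambda_j\prod_{v\in C}a_{jv}=h$.

Take a spanning tree of $C$ under the sibling relation. For each tree edge $e$, append independent fair signs $(\sigma_{je})_j$ to a hidden parent shared by its endpoints. Define
$$Q_v=\sum_j\lambda_j^{1/|C|}a_{jv}\prod_{e\ni v}\sigma_{je}\qquad(v\in C),$$
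and replace $k_v$ by $k_v+Q_v$ for $v\in C$. The result is a signed system on the same graph. The stated bound follows from
$$|a_{jv}|\le2\prod_w\|1/s_w\|_\infty,\qquad\sum_j\lambda_j^{1/|C|}\le\{2\Lambda(h)\}^{n/|C|}.$$

For nonempty $A\subseteq C$, expand $\prod_{v\in A}Q_v$ as an absolutely convergent sum over indices $(j_v)_{v\in A}$. A term has nonzero mean only if every tree edge meeting $A$ has both endpoints in $A$, with equal indices. Since the tree is connected, this requires $A=C$ and a common index. Hence $E(\prod_{v\in A}Q_v)=\mathbf 1(A=C)h$.

The signs are independent of the original hidden variables. Expanding the product of the new mechanisms over $S$ now gives (3). ∎

### Proof of Theorem 1

We first give a general construction. Start from a signed system with kernels $q^{(0)}_S=q_S$, all having finite $\Lambda$. Let $(q'_S)_{S\in\mathcal R}$ be any consistent family with $\Lambda(q'_C)<\infty$ for $C\in\mathcal I$. List the intrinsic sets as $C_1,\ldots,C_m$ in nondecreasing order of size.

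Suppose we have a signed system whose kernels $q^{(i-1)}_S$ have finite $\Lambda$ and agree with $q'$ on $C_1,\ldots,C_{i-1}$. Put
$$h_i=q'_{C_i}-q^{(i-1)}_{C_i}.$$
If $v$ is a sink of $C_i$, the districts of $C_i\setminus\{v\}$ are smaller intrinsic sets. The two families agree on them, so (1) gives $\int h_i\,d\nu_v=0$. Thus $h_i\in H_{C_i}$, and Lemma 1 gives a signed system with kernels
$$q^{(i)}_S=q^{(i-1)}_S+\mathbf 1(C_i\subseteq S)\,h_i\,q^{(i-1)}_{S\setminus C_i}.$$
These have finite $\Lambda$. They agree with $q'$ on $C_i$, and also on the earlier sets, none of which contains $C_i$. After $m$ steps, factorization over the districts of $V$ gives $q^{(m)}_V=q'_V$.

Now let $\max_C\Lambda(q'_C-q_C)\to0$. By induction on $i$, subadditivity and submultiplicativity give $\Lambda(h_i)\to0$ and $\Lambda(q^{(i)}_S-q_S)\to0$ for every $S$. The total change in each mechanism therefore tends to zero uniformly. If the first system is regular, so is the last once $\epsilon$ is small enough.

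For part 1, expansion in indicator functions bounds $\Lambda(h)$ by a constant times $\|h\|_\infty^{1/n}$. By Lemma A1, the intrinsic kernels depend continuously on the density.

For part 2, extend a $C^r$ function $h$ to a periodic function on a larger cube, with comparable $C^r$ norm. Expand it in products of sines and cosines in the continuous coordinates, and in indicators in the others. The coefficients at frequency $\ell$ are $O\{\|h\|_{C^r}(1+|\ell|)^{-r}\}$. There are at most $n$ continuous coordinates and $r/n>n$, so $\Lambda(h)$ is at most a constant times $\|h\|_{C^r}^{1/n}$. All the $q_S$ are $C^r$ by hypothesis, and by Lemma A1 the intrinsic kernels depend continuously on the density in $C^r$. ∎

### Proof of Proposition 1

Let $g\in H$. By (4), $\Phi_S(g)$ depends only on $x_{S\cup{\rm pa}(S)}$ and factorizes over the districts of $S$. Let $v$ be a sink of $S$. Terms of (4) with $v\notin A$ do not involve $x_v$. In a term with $v\in A$, only the factor $g_J$ with $v\in J$ involves $x_v$, and it integrates to zero. Hence the family is consistent.

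Conversely, given a bounded consistent family, the only possible choice of $g$ is defined recursively by
$$g_C=q_C-\sum_{A\subsetneq C}\ \prod_{J\in\mathcal D(A)}g_J\qquad(C\in\mathcal I).\tag{A1}$$
We show by induction on size that $g_C\in H_C$ for $C\in\mathcal I$ and $q_S=\Phi_S(g)$ for $S\in\mathcal R$. Sets with several districts are handled by factorization. If $v$ is a sink of $C\in\mathcal I$, the preceding calculation gives
$$\int g_C\,d\nu_v=q_{C\setminus\{v\}}-\Phi_{C\setminus\{v\}}(g)=0.$$
Thus $g_C\in H_C$, and (A1) says that $q_C=\Phi_C(g)$. This proves the first bijection, and Lemma A1 gives the second.

The set $\Omega$ is open because $\Phi_V$ is continuous and always integrates to one. For connectedness, fix $g\in\Omega$. Let $g^{(j)}$ retain the components with $C\subseteq\{1,\ldots,j\}$ and set the others to zero. At most one district of any set contains $j$, so
$$\Phi_V\{(1-t)g^{(j-1)}+tg^{(j)}\}=(1-t)\Phi_{\{1,\ldots,j-1\}}(g)+t\,\Phi_{\{1,\ldots,j\}}(g).$$
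For $0\le t\le1$, the right side is a mixture of two margins of $\Phi_V(g)$ and hence lies in $\mathcal P$. These segments join $0$ to $g$ within $\Omega$. ∎

Fix one sequence of operations from Lemma A1 for each member of $\mathcal R$, and follow these by (A1). This defines a map $\Psi$ on all of $\mathcal P$ whose restriction to $\mathcal N$ is the inverse of $\Phi_V$.

We also need an approximation fact. Conditional expectation under $\nu$, given a product of finite partitions, commutes with integration over each coordinate. It therefore maps $\bar H_C$ into $H_C$. It does not increase the uniform norm, and its values are finite sums of products, so have finite $\Lambda$. Since rectangles generate the product $\sigma$-field, every member of $\bar H_C$ is an $L^2$ limit of its conditional expectations along suitable partitions.

### Proof of Theorem 2

Let $F$ be admissible and vanish on $\mathcal M$. Choose an open ball $B\subset H$ about zero on which $\Phi_V\ge1/2$.

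First take $g\in B$ with every $\Lambda(g_C)$ finite. Then $\Lambda\{\Phi_C(tg)-1\}\to0$ as $t\to0$. Theorem 1, applied to the system $k_v\equiv1$, shows that $\Phi_V(tg)\in\mathcal M$ for small $t$. By (i), $F\{\Phi_V(tg)\}$ is analytic on an open interval containing $[0,1]$, so it vanishes at $t=1$. The approximation fact and (ii) extend this conclusion to every $g\in B$.

Let $\Omega_0$ be the interior of the zero set of $F\circ\Phi_V$ in $\Omega$. It is open and contains $B$. Suppose $g\in\Omega$ lies in its closure. Choose an open ball $B'\subseteq\Omega$ about $g$ and a point $g_0\in B'\cap\Omega_0$. Along the segment from $g_0$ to any point of $B'$, the function $F\circ\Phi_V$ is analytic and vanishes near $g_0$. Hence $B'\subseteq\Omega_0$, so $\Omega_0$ is also closed in $\Omega$. By connectedness $\Omega_0=\Omega$, and $F$ vanishes on $\mathcal N$.

For the converse, let $\Pi$ act on component $C$ by integrating out the variables outside $C\cup{\rm pa}(C)$ and centring in each sink of $C$. This is a projection onto $H$. The functional
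$$F_0(p)=\int\big[p-\Phi_V\{\Pi\Psi(p)\}\big]^2d\nu$$
is admissible. By Proposition 1, it vanishes exactly on $\mathcal N$, which contains $\mathcal M$. ∎

### Proof of Theorem 3

Put $\bar H=\prod_{C\in\mathcal I}\bar H_C$. A set has $C$ as a district exactly when it equals $C\cup A$ for some $A\subseteq V\setminus C^+$. Differentiating (4) therefore gives
$$Lh=\sum_{C\in\mathcal I}h_C\,\Phi_{V\setminus C^+}(g),$$
which is a bounded operator from $\bar H$ to $L^2(\nu)$.

For uniformly bounded families that are differentiable in $L^2$ at zero, the product rule holds. Indeed,
$$\frac{a_tb_t-a_0b_0}{t}=\frac{a_t-a_0}{t}\,b_t+a_0\,\frac{b_t-b_0}{t},$$
and $b_t\to b_0$ boundedly in measure. The reciprocal rule holds likewise under a uniform positive lower bound, and integration over a coordinate is bounded on $L^2$.

Consequently, along any path in $\mathcal N$ with score $s$, the coordinates $\Psi(p_t)$ are uniformly bounded and have derivative $K(ps)\in\bar H$. Here $K$ is a bounded linear operator that does not depend on the path. Differentiating $p_t=\Phi_V\{\Psi(p_t)\}$ gives $ps=LK(ps)$, so every score has the form (5).

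For $h\in H$, the family $\Phi_V(g+th)$ is a path with score $Lh/p$, and hence $KLh=h$. This identity extends to $\bar H$ by density. Thus $L$ is bounded below, so it is injective with closed range. This proves part 1.

For part 2, let $\mathcal W$ be the set of $h\in\bar H$ for which $Lh/p$ lies in the tangent space of $\mathcal M$. It is a closed subspace. As $\mathcal M\subseteq\mathcal N$, it suffices to prove $\mathcal W=\bar H$.

Fix a regular system generating $p$, a set $C\in\mathcal I$, and $f\in H_C$ with $\Lambda(f)<\infty$. Apply Lemma 1 to $tf$. For small $|t|$ the resulting system is regular, so
$$p_t=p+tfq_{V\setminus C}$$
is a path in $\mathcal M$. By (3) and (A1), its coordinate $g_J$ is constant unless $J\supseteq C$, and its coordinate $g_C$ changes by $tf$. Hence $\mathcal W$ contains a vector with component $f$ at $C$, whose other nonzero components are indexed by strict supersets of $C$.

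Now use downward induction on $|C|$. If $\mathcal W$ contains the coordinate spaces $\bar H_J$ for all intrinsic $J\supsetneq C$, we can subtract those other components. The functions $f$ are dense in $\bar H_C$, so $\mathcal W$ contains $\bar H_C$ as well. Thus $\mathcal W=\bar H$. ∎

### Proof of Theorem 4

A signed system gives a consistent family by (1). Conversely, given a consistent family, apply the construction in the proof of Theorem 1, starting from $k_v\equiv1$. Every function is a finite sum of products. Using these finite representations requires only finitely many signs.

This proves the equivalence and part 1. For a strictly positive law, Lemma A1 makes every kernel indexed by $\mathcal R$ positive. If no edge joins two observed vertices, every element of every set is a sink, so each $q_S$ is a margin of $q_V$. This proves part 2.

For part 3 we use mass functions, with all variables binary. Let $Z$ be uniform, $D=W=0$ and $Y=Z$. Define
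$$q_Z=\tfrac12,\qquad q_D(d\mid z)=\mathbf 1(d=0),\qquad q_W(w\mid d)=\mathbf 1(w=d),\qquad q_Y=\tfrac12,$$
and let $q_{DY}(d,y\mid z,w)$ be as follows.

| | $d=0$ | $d=1$ |
|---|---|---|
| $w=0$ | $\mathbf 1(y=z)$ | $\frac12-\mathbf 1(y=z)$ |
| $w=1$ | $\frac12$ | $0$ |

Summing over $y$ gives $q_D$, and summing over $d$ gives $q_Y$. Products over districts therefore form a consistent family. The product $q_Zq_Wq_{DY}$ is the stated law, which thus has a signed representation.

In any consistent family for this law, the margins of $Z$, $(Z,D)$ and $(Z,D,W)$ force $q_Z=1/2$, $q_D(0\mid z)=1$ and $q_W(0\mid0)=1$. Hence $q_{DY}(0,y\mid z,0)=\mathbf 1(y=z)$. If the family were nonnegative, (1) would give
$$2=q_{DY}(0,1\mid1,0)+q_{DY}(0,0\mid0,0)\le q_Y(1\mid0)+q_Y(0\mid0)=1.$$
This contradiction is the violation of (2), and shows that the law is not nested Markov. ∎
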